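# Linear arboricity up to an additive constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that the arcs of every digraph with in- and out-degrees at most $d$ can be partitioned into at most $d+C$ directed linear forests. Consequently, every graph of maximum degree $\Delta$ decomposes into $\Delta/2+O(1)$ linear forests. This establishes the Linear Arboricity Conjecture up to an additive constant. The error terms known before were $O(\sqrt\Delta\log^4\Delta)$ and, for graphs with $n$ vertices, $O(\log n)$.

## 1. Introduction and main results

A cycle cover of a digraph is a perfect matching in a bipartite graph, so by König's theorem a $d$-regular digraph splits into $d$ cycle covers. Long paths are harder to find than matchings, but they can be extracted from a cover with few cycles. Barvinok [Ba13] showed that if the weights on the complete digraph with $n$ vertices lie between two positive constants, then a random cycle cover typically has $O(\log n)$ cycles, which can be patched into a Hamiltonian cycle. Vishnoi [Vi12] bounded the number of cycles in regular graphs. Christoph, Draganić, Girão, Hurley, Michel and Müyesser [C+25a] obtained the sharp estimate $O(n\log d/d)$ for $d$-regular digraphs.

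Here we treat all $d$ covers at once and make them free of cycles by setting aside a bounded number of arcs at each vertex. The proof has three ingredients.

1) A topological form of Hall's theorem gives an almost complete cycle cover in which every cycle passes through a random path planted in advance.

2) Such cycles can be patched together using only a sparse reserve of arcs.

3) The graph left at the end consists mostly of the reserve and has small codegrees. Repeating the procedure on it costs much less, so the losses are summable.

**(1.1) Linear arboricity.** A *linear forest* is a union of vertex-disjoint paths. The *linear arboricity* $\operatorname{la}(G)$ of a simple graph $G$ is the least number of linear forests that partition its edges. If $G$ has maximum degree $\Delta$, then $\operatorname{la}(G)\ge\Delta/2$. Akiyama, Exoo and Harary [AEH80] conjectured that $\operatorname{la}(G)\le\lceil(\Delta+1)/2\rceil$.

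**(1.2) Theorem.** *There is an absolute constant $C$ such that every graph $G$ of maximum degree $\Delta$ satisfies*
$$\operatorname{la}(G)\le \Delta/2+C.$$

Alon [Al88] proved the conjecture with an error $o(\Delta)$. The error was reduced to $O(\Delta^{2/3}\log^{1/3}\Delta)$ in [AS16], to $O(\Delta^{0.661})$ by Ferber, Fox and Jain [FFJ20], and to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle [LP23]. For graphs with $n$ vertices, the error $O(\log n)$ was obtained in [C+25b]. See [DK26] for a recent account.

**(1.3) Digraphs.** Our digraphs have no loops or parallel arcs, but opposite arcs are allowed. A *directed linear forest* is a union of vertex-disjoint directed paths. The directed problem goes back to Nakayama and Péroche [NP87]. We deduce Theorem 1.2 from the following result.

**(1.4) Theorem.** *There is an absolute constant $C$ such that the arcs of every digraph with in- and out-degrees at most $d$ can be partitioned into at most $d+C$ directed linear forests.*

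In particular, a $d$-regular digraph on $n$ vertices has $d$ arc-disjoint spanning linear forests with at most $Cn$ paths in total. For dense digraphs, these forests are on average a bounded number of arcs away from Hamiltonian cycles. Our constant $C$ is very large, and we do not prove the exact conjecture.

**(1.5) Sources of the method.** We apply the topological Hall theorem of Aharoni and Haxell [AH00] and Meshulam [Me03] to a variant of Kozlov's complex of directed forests [Ko99]. The description of a set with small boundary by a short code follows Sapozhenko [Sa87]. The local lemma over connected sets is used as in Bilu and Linial [BL06], and Lemma 4.1 is related to [GKK10]. Working with successively sparser reserves is familiar from Kühn and Osthus [KO13]. Merging two cycles by exchanging two arcs is the operation used in [Ba13].

## 2. Preliminaries

**(2.1) Notation.** Each vertex $v$ gives two *points*, its *tail* $v^+$ and its *head* $v^-$. An arc $u\to v$ joins $u^+$ to $v^-$. Degrees, neighborhoods, codegrees, distances and 4-cycles refer to this bipartite graph. Paths and all other cycles refer to the digraph. We identify a set of vertices with the set of its points.

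For a set $\Sigma$ of points, $\Sigma^+$ and $\Sigma^-$ are its tails and heads, and $\partial\Sigma$ is the number of arcs with exactly one end in $\Sigma$. We write $e(X,Y)$ for the number of arcs between $X$ and $Y$. Asymptotic notation refers to $d\to\infty$, uniformly in the number of vertices. We omit rounding of large numbers and use the Chernoff and Bernstein inequalities freely.

**(2.2) The local lemma.** Suppose each bad event $E$ depends on a set $V(E)$ of independent variables. All bad events can be avoided if there are numbers $0<\delta_\omega\le1/2$ such that, for every variable $\omega$,
$$\sum_{E:\ \omega\in V(E)}\mathbf P(E)\exp\Big(2\sum_{\omega'\in V(E)}\delta_{\omega'}\Big)\le\delta_\omega .$$
This is the asymmetric local lemma [AS16], with the summands as the weights of the events.

Taking $\delta_\omega=d^{-O(1)}$, we can avoid *local events*. These are events of probability $\exp(-\Omega(\log^2d))$, each depending on $d^{O(1)}$ variables, with each variable affecting $d^{O(1)}$ of them.

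We need one more form. Suppose objects $\omega$ are selected independently with probabilities $p_\omega=o(1)$. Certain sets of at most 30 objects, called *conflicts*, must not be selected entirely. Say that the conflicts have *weight at most* $\gamma\le1$ if, for each $\omega$, the sum over conflicts containing $\omega$ of the product of the other probabilities is at most $\gamma$. Take $\delta_\omega=2\gamma p_\omega+\tau_\omega$ with $\tau_\omega=o(1)$. It then suffices that the remaining bad events satisfy
$$\sum_{E:\ \omega\in V(E)}\mathbf P(E)\exp\Big(\sum_{\omega'\in V(E)}(4\gamma p_{\omega'}+2\tau_{\omega'})\Big)\le\tau_\omega. \tag{2.2.1}$$

**(2.3) Codes.** Consider a bipartite graph with degrees $(1+o(1))g$, where $\sqrt d\le g\le d$, and put $\rho=1000\log d/g$. A *code* is a triple $Z=(Z_0,Z_1,Z_2)$ of sets of points, of total size $|Z|$. It describes the set
$$\Sigma(Z)=Z_1\,\triangle\,\{z:\ |N(z)\cap Z_0|\ge\rho g/2\}.$$
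The set $Z_2$ will carry additional information.

Join two points of a code if their distance is at most 4. A function of $Z$ is *additive* if it is the sum of its values on the resulting connected parts. There are $d^{O(j)}$ connected codes of size $j$ within bounded distance of a given point.

Suppose each of our independent variables is located at one or two points, with $d^{O(1)}$ variables at each point. Consider $d^{O(1)}$ additive random functions $\Phi$ such that $\mathbf E e^{\Phi(Z)}\le1$ and $\Phi(Z)$ depends only on variables within distance 4 of $Z$. Apply Section 2.2 to the events $\Phi(Z)>C|Z|\log d$, with $Z$ connected and $C$ large. We get an outcome that avoids any given local events and satisfies
$$\Phi(Z)\le C|Z|\log d\quad\text{for all }\Phi\text{ and }Z. \tag{2.3.1}$$

**(2.4) Lemma.** *Suppose every point has $o(g)$ neighbors outside a set $\Omega$. For every $\Sigma\subset\Omega$ there is a code with $Z_2=\emptyset$, $\Sigma(Z)\cap\Omega=\Sigma$ and*
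$$|Z|=O\big((e(\Sigma,\Omega\setminus\Sigma)+|\Sigma|\log d)/g\big).$$

*Proof.* Put each point of $\Sigma$ into $Z_0$ with probability $\rho$, and let $Z_1$ consist of the misclassified points of $\Omega$. A point incident to at most $g/10$ arcs between $\Sigma$ and $\Omega\setminus\Sigma$ is misclassified with probability at most $d^{-3}$, and only if it belongs to $\Sigma\cup N(\Sigma)$. The other points number at most $20e(\Sigma,\Omega\setminus\Sigma)/g$. Take expectations. ∎

**(2.5) Lemma.** *In a digraph, declare some vertices to be roots and some points to be sinks. For sets $S\subset I$ of heads, call a tail served if it has an arc into $I$ which is incident to a root or ends in $S$. Suppose that*

*(1) for every $I$ containing no sink, there is $S\subset I$ such that at least $|I|+|S|$ tails are served;*

*(2) for every $I$, there is $S\subset I$ such that at least $|I|+|S|$ tails are served or are sinks.*

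*Then there is a set of arcs that covers each point at most once, misses only sinks, and has a root on each of its cycles.*

*Proof.* Add equally many new tails and new heads, more than the number of vertices, all on distinct new vertices. Join each new tail to all new heads and all sink heads, and each sink tail to all new heads. No new arc lies on a cycle.

Call a cycle *forbidden* if it has no root. Let $\mathcal K$ be the simplicial complex of sets of arcs with distinct tails and no forbidden cycle. Let $\mathcal K_I$ be its subcomplex on the arcs with heads in $I$. For a complex, let $\eta$ be the supremum of all $j$ such that its reduced rational homology vanishes in dimensions at most $j-2$. The topological Hall theorem [AH00], [Me03] states that if $\eta(\mathcal K_I)\ge|I|$ for every $I$, then some face has one arc at each head. Such a face also covers all tails, and its old arcs form the required set.

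Suppose that each tail of a set $X$ has a *designated* arc into $I$, which either lies on no forbidden cycle or ends in $S$. We claim that
$$\eta(\mathcal K_I)\ge|X|-|S|.$$
We prove this bound, by induction on $|E|$, for every complex $\{\sigma\subset E:\sigma\cup F_0\in\mathcal K\}$. Here $E$ contains the designated arcs, and $F_0$ is a face disjoint from $E$ with no tail in $X$.

Let $e\in E$ be undesignated. If $e$ is not a vertex of the complex, delete it. Otherwise, the Mayer–Vietoris sequence gives
$$\eta\ge\min\{\eta(\text{deletion of }e),\ \eta(\text{link of }e)+1\}.$$
Passing to the link adds $e$ to $F_0$ and removes at most one tail from $X$, so induction applies.

If all arcs of $E$ are designated, then the forbidden cycles of $E\cup F_0$ are vertex-disjoint, and each meets $S$. The complex is either a cone or a join of boundaries of simplices, one for each such cycle. Hence $\eta\ge|X|-|S|$.

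If $I$ contains a new head, apply the claim with condition (2), adding all new tails to $X$. If it contains a sink head and no new head, the new tails alone suffice. In the remaining case use condition (1). ∎

**(2.6) Three standard facts.** First, a bipartite graph has a subgraph with degrees between integer bounds $\mathrm{lo}\le\mathrm{hi}$ if and only if
$$\mathrm{lo}(X)\le\mathrm{hi}(W)+e(X,W^c)$$
for all subsets $X,W$ of opposite sides. This follows from the theory of integral flows [Sc03].

Second, suppose a bipartite graph has $e$ edges, sides of size at most $N$, and at most $Q$ four-cycles through each edge. By the Cauchy–Schwarz inequality it has at least $e^4/N^4$ homomorphic 4-cycles, and so
$$e^3\le N^4(Q+2N). \tag{2.6.1}$$

Third, if each element belongs to at most three sets of a family, then any weights in $[0,1]$ on the elements can be rounded to $0$ or $1$, changing the weight of each set by less than 3 [BF81].

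## 3. Proofs of Theorems 1.2 and 1.4

**(3.1) Adding arcs.** We will sometimes have equally long lists of tails and heads, possibly with repetitions, each entry of which needs one new arc. We then take many disjoint copies of the digraph, indexed cyclically, and join the $j$-th tail in copy $i$ to the $j$-th head in copy $i+j$. This creates no loops or parallel arcs. Everything constructed earlier is copied as well and keeps its name.

Put $\epsilon=10^{-12}$. Call a $d$-regular digraph *$m$-diffuse* if it is the union of a graph with codegrees at most $d^2/m$ and a graph with degrees at most $d^{1-\epsilon/2}$. Every $d$-regular digraph is $d$-diffuse.

A *charge* on a cycle is a probability distribution on its arcs with all values at most $1/3$.

**(3.2) Proposition.** *Let $d$ be sufficiently large, $a=d^\epsilon$, $d\le m\le a^2d$ and $\pi=(d/m)^{1/3}$. Let $G$ be $d$-regular and $m$-diffuse. Let $B$ be a set of vertices occupying at most a fraction $\beta\le1/10$ of each neighborhood. After taking copies and adding arcs, we can find a vertex set $A$ disjoint from $B$ and partition the arcs into $F_1,\dots,F_{d-d'}$, $L$ and $G'$ so that:*

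*(1) each $F_i$ covers every point at most once, and the cycles of all the $F_i$ have charges whose total at each point is $O(d/m+1/a)$;*

*(2) $L$ has degrees $O(1)$, and both ends of each of its arcs lie in $A$;*

*(3) $G'$ is $d'$-regular and $(d/2)$-diffuse, where $d'=(1+o(1))d/a$, and $A\cup B$ occupies at most a fraction $\beta+2\pi+4/a$ of each of its neighborhoods.*

We prove the proposition in Sections 4–6.

**(3.3) Proof of Theorem 1.4.** By Section 3.1 we may assume that the digraph is $d$-regular. Fix a large constant $d_0$, and apply Proposition 3.2 repeatedly until the degree falls below $d_0$.

In the first application take $m=d$. In each later one take $m$ to be half the previous degree. The set $B$ is empty in the first two applications..After that, it is the union of the earlier sets $A$, excluding the first.

In each application after the first we have $d/m\le3/a$, and hence $\pi\le2a^{-1/3}$. The successive values of $a$ decrease at least geometrically and stay above $d_0^\epsilon$. So the sum of the numbers $a^{-1/3}$ is as small as we like. It follows that $\beta\le1/10$ throughout, and that the total charge at each point is $O(1)$.

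Each vertex belongs to at most two of the sets $A$. Thus the graphs $L$ and the last graph $G'$ together have bounded degrees.

We have produced at most $d$ graphs $F_i$. Multiply all charges by 3 and round them as in Section 2.6, with one set for each cycle and one for each point. This selects at least one arc on each cycle and $O(1)$ arcs at each point. Deleting the selected arcs turns every $F_i$ into a linear forest.

All the arcs set aside form a digraph of bounded degree. By König's theorem, it splits into $O(1)$ unions of disjoint paths and cycles, and each of these splits into two linear forests. Finally, restrict the partition to one copy of the original digraph. ∎

**(3.4) Proof of Theorem 1.2.** Orient $G$ with in- and out-degrees at most $\lceil\Delta/2\rceil$, and apply Theorem 1.4. ∎

## 4. The reserve and the pool

We now work under the assumptions of Proposition 3.2. Put
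$$\nu=a^{200}/d,\quad T=a^{300},\quad q=T^{-1000},\quad \ell=T^{3000},\quad \ell'=\ell^4,\quad s=(\ell')^{20}.$$
Then $s\le d^{0.0001}$. The absolute constants $C_0,k,C_1,\Lambda_0,K$ below are chosen in this order.

Call a set $\Sigma$ of points *closed* if $\partial_G\Sigma\le d^{0.99}|\Sigma|$. A quantity is *negligible* if it is $O(d^{-0.005}|\Sigma|)$. Counting arcs gives the following fact:

(∗) A set with $O(d^{0.9})$ points in each $G$-neighborhood meets every closed set $\Sigma$ in a negligible number of points.

**(4.1) Lemma.** *Let $t=d^{0.7}$. There are integers $r=(1+o(1))d/a$ and $r_0=(1+o(1))d^{0.2}$, and arc-disjoint subgraphs $R,Q_1,\dots,Q_t$ of $G$, with the following properties.*

*(1) The degrees in $R$ equal $r$, and those in each $Q_i$ equal $r_0$, with one kind of exception. There is a set $Y$, with $O(d^{0.9})$ points in each $G$-neighborhood, at each point of which one of these graphs may be off by 1.*

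*(2) If $\partial_{Q_i}\Sigma\le d^{0.18}|\Sigma|$ for some $i$, then $\Sigma$ is closed.*

*(3) The codegrees of $R$ are at most $1.5r^2/d$. Also, $R$ is the union of a graph with codegrees at most $3r^2/m$ and a graph with degrees at most $2r/\sqrt a$. The set $B$ occupies at most a fraction $\beta+1/a$ of each $R$-neighborhood.*

*Proof.* Assign the arcs independently to disjoint graphs $G_0,\dots,G_t$, or to none of them. Let the expected degree $\kappa$ be $d/a$ in $G_0$ and $d^{0.2}$ in the others, and write $\alpha=\kappa^{-0.1}$. Assign the vertices independently to disjoint sets $Y_0,\dots,Y_t$, each with probability $d^{-0.8}$.

By avoiding local events, we make all degrees, codegrees and neighborhood counts differ from their means $\mu$ by $O(\sqrt\mu\log d+\log^2d)$. Let $\xi(Z)$ count the arcs of $G_i$ with tail in $\Sigma(Z)$ and head outside it. We also impose (2.3.1) for $\Phi=\alpha((1-\alpha)\mathbf E\xi-\xi)$.

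Let $o(\Sigma)$ and $o_i(\Sigma)$ count the arcs from $\Sigma^+$ to heads outside $\Sigma$, in $G$ and $G_i$ respectively. If $|\Sigma^+|\ge|\Sigma^-|$, then $\partial_G\Sigma\le2\,o(\Sigma)$, and Lemma 2.4 gives
$$o_i(\Sigma)\ge(1-2\alpha)\frac{\kappa}{d}\,o(\Sigma)-d^{-0.85}|\Sigma|. \tag{4.1.1}$$
We impose the symmetric condition with heads and tails exchanged as well.

Every point has at least $d^{0.2}/2$ neighbors in $Y_i$, so
$$|Y_i\cap\Sigma|+2\,o(\Sigma)/d\ge d^{-0.8}|\Sigma|/2.$$
Put $\kappa'=\lfloor(1-3\alpha)\kappa\rfloor$. Since $o(\Sigma)\ge d(|\Sigma^+|-|\Sigma^-|)$, we obtain
$$o_i(\Sigma)+|Y_i\cap\Sigma|\ge\kappa'(|\Sigma^+|-|\Sigma^-|).$$
By Section 2.6, $G_i$ has a subgraph with degrees $\kappa'$ outside $Y_i$ and within 1 of $\kappa'$ on $Y_i$. These subgraphs are $R,Q_1,\dots,Q_t$, and (1) and (3) follow. Each $Q_i$ omits $O(d^{0.18})$ arcs of $G_i$ at each point, so (4.1.1) gives (2). ∎

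We call $R$ the *reserve*. Let $A$ contain each vertex outside $B$ with probability $\pi$. By avoiding local events, we make $A$ occupy a fraction between $0.8\pi$ and $1.1\pi$ of every neighborhood in $G$ and in $R$.

**(4.2) Smoothing.** Let $P$ be the adjacency matrix of the bipartite graph $G$, divided by $d$. Since $G$ is $m$-diffuse,
$$\|Pf\|_2\le\|f\|_1/\sqrt m+2a^{-1/2}\|f\|_2.$$
Hence, for $j_0=3/\epsilon$, the columns of $P^{j_0}$ have norm $O(m^{-1/2})$. All entries of $P^j$ with $j\ge2j_0$ are therefore at most $C_0/m$. By Lemma 4.1(3), the same holds for the adjacency matrix of $R$ divided by $r+1$.

Put
$$M=\Big(\frac{\mathrm{Id}+P}{2}\Big)^sP^{2j_0},$$
and let $u_w$ be the column of $M$ indexed by a point $w$. The matrix $M$ is symmetric and doubly stochastic, with entries at most $C_0/m$. If $f$ is the indicator of a closed set $\Sigma$, then
$$\|f-Mf\|_1\le(s+2j_0)\|f-Pf\|_1\le4sd^{-0.01}|\Sigma|. \tag{4.2.1}$$

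Call a point $z$ *$w$-rough* if the average of $|u_w(y)-u_w(z)|$ over $y\in N_G(z)$ exceeds $(\ell')^{-4}/m$. Call an arc *$w$-heavy* if one of its ends is $w$-rough, or if $u_w$ changes along it by more than $(\ell')^{-4}/m$. By the spectral theorem,
$$\sum_{yz\in G}(u_w(y)-u_w(z))^2=d\langle u_w,(\mathrm{Id}-P)u_w\rangle=O\big(d/(sm)\big).$$
So the number of $w$-heavy arcs is $O(dm(\ell')^8/s)$, which is at most $r^2s^{-1/2}$. Since $M$ is stochastic, each arc is heavy for at most $d^2$ points $w$.

**(4.3) Items.** Call an arc of $R$ *dense* if it lies in at least $qr^2$ four-cycles of $R$, and *sparse* otherwise. We plant three kinds of directed paths of $R$, called *items*. Each item must have at most $k$ arcs that are $w$-heavy, for every $w$.

- A *rod* has $\ell$ arcs and weight $\nu(r+1)^{-\ell}$. It is *dense* if it has a dense arc. Otherwise it is *sparse*, and it must then have at most $q^{1/4}\ell$ vertices in each $R$-neighborhood.
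- An *anchor* has $\ell'$ arcs and weight $\nu(r+1)^{-\ell'}$.
- A *filler* is a single arc. Its weight is $\nu\ell/r$ minus the total weight of the sparse rods through it.

Fillers and arcs of sparse rods are called *nodes*. Thus every arc of $R$ has weight $\nu\ell/r$ as a node.

**(4.4) Lemma.** *For a suitable constant $k$, a random walk of length $\ell$ in $R$, having a prescribed arc at a prescribed position, is a rod with probability $1-O(d^{-1/2})$. The same holds for length $\ell'$ and anchors.*

*Proof.* Expose the walk in both directions from the prescribed arc. It repeats a vertex with probability $O((\ell')^2/r)$.

Given the walk so far, the arc two steps ahead is $w$-heavy with probability at most $2s^{-1/2}$. Take a union bound over the first heavy arc, the at most $d^2$ choices of $w$ for that arc, and the positions of further heavy arcs. The restriction on heavy arcs then fails with probability at most $2\ell'd^2(2\ell's^{-1/2})^{k/4-2}$. This is less than $1/d$ for large $k$.

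By (2.6.1), there are $O(q^{1/3}r^2)$ sparse arcs between two $R$-neighborhoods. So the arc two steps ahead is sparse and enters a given neighborhood with conditional probability $O(q^{1/3})$. Treating even and odd steps separately, $q^{1/4}\ell/3$ such entries occur with probability $\exp(-\Omega(q^{1/4}\ell))$. Take a union bound over the time of the first visit and the $O(r)$ neighborhoods containing the vertex then visited. ∎

**(4.5) Tests.** A *test* is one of the following functions $\varphi$ from items to $[0,1]$. We write $\bar\varphi$ for its weighted sum over all items.

(T1) For each $G$-neighborhood $N$, the indicators of three properties: being a rod or filler that meets $N$, being an anchor that meets $N$, and being a rod that starts in $N$.

(T2) For each $R$-neighborhood $N$, the sum of $h(e)/(q^{1/4}\ell)$ over the nodes $e$ of the item that have an end $y\in N$. Here $h(e)$ is one of:

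- the constant 1;
- the indicator that the other end of $e$ is in $A$;
- the indicator that $y$ is in another given $R$-neighborhood;
- $\operatorname{codeg}_R(y,z)/(r+1)$, for a given $z\in N$.

(T3) For each dense arc $e=(v\to u)$, fix a set $\mathcal P_e$ of $qr^2$ *partners*. These are arcs $v'\to u'$ of $R$ with $v'\ne v$ and $u'\ne u$, such that $v\to u'$ and $v'\to u$ belong to $R$. On an anchor having $X$ partners at even positions, the test equals $\varphi_e=\min\{1,X/\ell^3\}$. On other items it is zero.

The items on which a test is nonzero have total weight at most $s$. Each item affects at most $d^3$ tests. We claim that
$$\bar\varphi_e=\Omega(\nu m). \tag{4.5.1}$$
Write $\int$ for the weighted sum over anchors. Lemma 4.4 gives $\int X=\Theta(\nu\ell'qr)$. Given a partner at one position, a position more than $2j_0+1$ steps away holds a partner with probability $O(qr/m)$, by Section 4.2. Since $\ell'qr/m\ge\ell^3$, we get
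$$\int(X^2+\ell^3X)=O(\ell'qr/m)\int X.$$
Now (4.5.1) follows from the Cauchy–Schwarz inequality $(\int X)^2\le\bar\varphi_e\int(X^2+\ell^3X)$.

Put $n_\omega=2d$ if $\omega$ is an anchor, and $n_\omega=a^{60}d$ for all other items.

**(4.6) Lemma.** *There are a family of items, called the pool, and a subgraph $L_0$ of $R[A]$, all pairwise arc-disjoint, such that:*

*(1) each vertex lies on $O(a^{260}\ell)$ rods and fillers and on $O(\nu d\ell')$ anchors of the pool, and each point of $A$ has degree between $\ell^2/2$ and $2\ell^2$ in $L_0$;*

*(2) for every test, the sum of $\varphi(\omega)/n_\omega$ over the pool is within 1 of $\bar\varphi$;*

*(3) for every $w$, at most $ds^{-1/3}$ pool items contain a $w$-heavy arc;*

*(4) for every subset $N'$ of a $G$-neighborhood, $a^{260}|N'|+O(a^{130}d)$ pool rods start in $N'$;*

*(5) for every closed $\Sigma$, the number of arcs of the pool and of $L_0$ with exactly one end in $\Sigma$ is negligible.*

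*Proof.* Select each item $\omega$ with probability $n_\omega$ times its weight. Select each arc of $R[A]$ for $L_0$ with probability $\ell^2/(\pi r)$. Two objects conflict if they share an arc, and these conflicts have weight at most $\gamma=d^{-0.9}$. In (2.2.1), take $\tau_\omega=d^{-3\ell'}$ for anchors and $\tau_\omega=d^{-3\ell}$ for other objects. The sum of $\tau_\omega$ over the objects through a vertex is less than $d^{-10}$.

Each count in (1) fails its bound with probability exponentially small in that bound. The bound exceeds $\log(1/\tau_\omega)$ by a power of $a$ for the objects involved, so (2.2.1) allows these events.

For (4), we require that in each neighborhood the numbers of rods starting at the individual vertices deviate from $a^{260}$ by at most $2a^{130}d$ in total absolute value. These numbers are independent, and by Lemma 4.4 their means are $(1-O(d^{-1/2}))a^{260}$. This requirement, and each requirement in (2) and (3), fails with probability at most $\exp(-d^{0.3})$. Each involves objects of total probability at most $ds^2$. Again (2.2.1) applies.

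For (5), let $\xi(Z)$ count the arcs of selected objects with exactly one end in $\Sigma(Z)$. This function is additive, and each object contributes at most $\ell'$ to it. Therefore
$$\mathbf P\big(\xi>3\mathbf E\xi+C(\ell')^2|Z|\log d\big)\le\exp\big(-\mathbf E\xi/\ell'-C\ell'|Z|\log d\big).$$
The objects involved have total probability at most $\mathbf E\xi$, and $4\gamma<1/\ell'$. So we can avoid these events for all connected $Z$ as well. For a closed set, Lemma 2.4 gives a code of size $O(d^{-0.01}|\Sigma|)$, and $\mathbf E\xi\le sd^{-0.01}|\Sigma|$. This proves (5). ∎

By integrality of flows, $L_0$ has a subgraph with degrees on $A$ between $2(K+21)$ and $8(K+21)$. Using a balanced orientation of this subgraph, assign to each point of $A$ its own $K+21$ incident arcs. To *discard at* a point means to move one of its arcs to $L$. We will discard at most $K+21$ times at each point of $A$, and nowhere else. This ensures Proposition 3.2(2).

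## 5. Covers whose cycles contain rods

**(5.1) The rounds.** Start with the working graph $\Gamma=G-R-Q_1-\dots-Q_t$ and the nominal degree $g=d-r-tr_0$. The rounds are grouped into batches of $d^{0.3}$. At the start of batch $i$, add $Q_i$ to $\Gamma$ and increase $g$ by $r_0$. During that batch, write $H=\Gamma-Q_i$.

In each round we *plant* some unused pool items and choose some sinks in $A$. No point will be a sink in more than $K$ rounds. We then find a set $F$, made of the planted arcs and some arcs of $\Gamma$, with the following property:

(F) $F$ covers each point at most once, misses only sinks, and contains a planted rod on each of its cycles.

We remove $F$ from $\Gamma$ and decrease $g$ by 1. We discard at every point missed by $F$. Using Section 3.1, we give the other end of each discarded arc one new arc in $\Gamma$.

We stop as soon as $g<d/a^2$. There are at most $d$ rounds, so there are enough graphs $Q_i$. In every round $g/m\ge a^{-4}$, so negligible quantities are $o(g|\Sigma|/m)$.

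Each point receives $O(1)$ new arcs in total. Before every round,
$$\deg_\Gamma z=g+\#\{\text{arcs at $z$ planted or discarded earlier}\}+\chi(z), \tag{5.1.1}$$
where $|\chi|\le1$ and $\chi=0$ outside $Y$.

Call an arc of $R$ *spent* if it belongs to the pool or to $L_0$, or joins two vertices planted in the same earlier round. By Lemmas 4.6(1) and 5.2(1), each point has at most $s^3$ spent arcs.

The rest of this section describes one round. We write $\Pi^+$ and $\Pi^-$ for the tails and heads of its planted arcs.

**(5.2) Lemma.** *We can plant vertex-disjoint unused items so that the following hold.*

*(1) The sum of each test over the planted items is $\lambda\bar\varphi+O(\sqrt{\bar\varphi}\log d+\log^2d)$. Here $\lambda\in[1/2,1]$ depends only on the round and on whether the test concerns anchors. In particular, every $G$-neighborhood contains at most $\ell^3$ vertices of planted rods and fillers, and at most $s$ planted vertices.*

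*(2) For every point $z$, at most $\log^2d$ planted items contain the other end of a spent arc at $z$.*

*(3) For all tails $u,v$, the number of planted rods starting in $N'=N_H(u)\cap N_\Gamma(v)$ is $\nu|N'|+O(a^{-50}\nu g)$.*

*(4) For every closed $\Sigma$, we have $|e_\Gamma(\Sigma,\Pi^-)-e_\Gamma(\Sigma,\Pi^+)|\le C_1g|\Sigma|/m$.*

*Proof.* Select each unused item $\omega$ with probability $1/n_\omega$. The items through any vertex have total probability $O(\mu)$, where $\mu=\nu\ell'$. Two items conflict if they share a vertex. We use (2.2.1) with $\gamma=d^{-0.9}$ and $\tau_\omega=d^{-10}$.

Require every test to be within $\sqrt{\bar\varphi}\log d+\log^2d$ of its current expectation. After $c$ rounds with this property, that expectation is $(1-1/n_\omega)^c\bar\varphi$, up to an error of the same order, because $c/n_\omega\le1/2$. This gives (1).

The expectation in (2) is $o(1)$. For (3), by (T1) the earlier rounds have used $O(a^{200}d)$ rods starting in any $G$-neighborhood. By Lemma 4.6(4), the expected count is therefore $\nu|N'|+O(a^{140})$, while $\nu g\ge a^{198}$.

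Require also that, for each $w$, at most $k$ selected items contain a $w$-heavy arc. By Lemma 4.6(3), this fails with probability at most $s^{-k/3}$, which is less than $d^{-100}$ if $k$ is large enough.

Every bad event so far has probability at most $d^{-100}$ and involves items of total probability at most $s^2$. Each item affects at most $d^4$ of them. Thus they fit within (2.2.1).

For (4), let $P_\Gamma$ be the adjacency matrix of $\Gamma$ divided by $g$. Write $\nabla f(e)$ for the value of $f$ at the head of $e$ minus its value at the tail. We arrange that, for every $w$,
$$\sum_{e\text{ planted}}\nabla(P_\Gamma u_w)(e)\quad\text{is within }O(1/m)\text{ of its expectation}. \tag{5.2.1}$$
The $w$-heavy arcs contribute $O(k^2C_0/m)$ to both the sum and its expectation. Since $g\ge d/a^2$, the remaining arcs of an item contribute at most $\theta_0=4a^2(\ell')^{-3}/m$ in absolute value.

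Group the items according to the interval $(\theta_j/2,\theta_j]$ containing the absolute value of this remaining contribution, where $\theta_j=2^{-j}\theta_0$. The entries of $P_\Gamma M$ have a common denominator $d^{O(s)}$, so only $j=O(s\log d)$ occur.

Since $\|P_\Gamma u_w\|_1=O(1)$, group $j$ has total probability $O(\mu/\theta_j)$. By Bernstein's inequality, its sum deviates from its mean by more than $1/((j+1)^2m)$ with probability $\exp(-\Omega(y_j))$, where
$$y_j=\frac1{(j+1)^4m^2\mu\theta_j}\ge\frac{2^j\ell'}{(j+1)^4}.$$
The exponent in (2.2.1) for this event is $O(d^{-0.9}\mu/\theta_j)=o(y_j)$. An item lies in group $j$ for $O(\ell'/\theta_j)=\exp(o(y_j))$ points $w$. Hence all these events can be avoided too, and (5.2.1) follows.

Now let $f$ be the indicator of a closed set $\Sigma$. The difference in (4) equals $g\sum_{e\text{ planted}}\nabla(P_\Gamma f)(e)$. By (1) and (4.2.1), replacing $f$ by $Mf=\sum_{w\in\Sigma}u_w$ changes it negligibly. By (5.2.1), the result is within $O(g|\Sigma|/m)$ of its expectation. That expectation is at most
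$$\sum_{e\text{ in the pool}}|\nabla f(e)|+s\|P_\Gamma Mf-f\|_1$$
in absolute value. The first term is negligible by Lemma 4.6(5). The second is negligible by (4.2.1) and the bound $\|P_\Gamma f-f\|_1=O(a^2d^{-0.01}|\Sigma|)$. ∎

**(5.3) Roots.** Contract each planted item to one vertex, which keeps the head of its first vertex and the tail of its last. The points of the contracted digraph are called *free*. For the rest of the round, ignore the arcs of $\Gamma$ that have become loops.

Make each vertex of the contracted digraph a root with probability $p=a^{20}/d$. Independently, put each free head into a set $U'$ with probability $d^{-0.7}$. Let $U$ consist of $U'$ and the heads of roots. Call a free tail *ordinary* if it is not the tail of a root. Let $\Omega$ consist of the ordinary tails and all free heads.

The following arcs between free points are *usable*:

- from an ordinary tail, all arcs of $H$, and all arcs of $\Gamma$ with head in $U$;
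- from a root tail, the arcs of $H$ that lead to the start of a planted rod.

Thus every cycle of usable arcs through a root contains a rod.

For a free tail $u$, let $x_u$ be the uniform distribution on the starts of planted rods in $N_H(u)$. For a tail $v$, put
$$c(u,v)=x_u(N_\Gamma(v))-\frac1g\,\#\{\text{free heads in }N_\Gamma(u)\cap N_\Gamma(v)\}.$$
Lemma 5.2(3) gives
$$c(u,v)=O(a^{-50}),\qquad\sum_u|c(u,v)|=O(g),\qquad\sum_uc(u,v)=O(a^{-50}g).$$
By avoiding local events, we ensure two things. Every neighborhood in $G$ or $\Gamma$ contains at most $3a^{20}$ root points and at most $2d^{0.3}$ points of $U$. Also, for every $v$,
$$\Big|\sum_{u\text{ root tail}}c(u,v)\Big|\le a^{-10}. \tag{5.3.1}$$

At the same time we impose conditions indexed by codes $Z$ in $\Gamma$. Let $\Theta$ be either $\Sigma(Z)$ or its complement. Call an ordinary tail a *witness* if it lies outside $\Theta$ or in $Z_2$. Define two sets of free heads in $\Theta$:

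- $W_1$ consists of those adjacent to a witness;
- $W_2$ consists of those adjacent to more than 100 ordinary tails outside $\Theta$.

We require that, for both choices of $\Theta$,
$$\begin{aligned}W_1\text{ contains no root}&\ \Longrightarrow\ |W_1|=O(|Z|\log d/p),\\ W_2\cap U=\emptyset&\ \Longrightarrow\ |W_2|=O(d^{0.7}|Z|\log d).\end{aligned} \tag{5.3.2}$$
The second condition follows from (2.3.1) with $\Phi=d^{-0.7}|W_2|/2-|W_2\cap U'|$.

For the first, order the contracted vertices. Let $W_1^<$ consist of the heads in $W_1$ adjacent to a witness that comes earlier in this order. Membership of a head in $W_1^<$ is determined before we reveal whether it is a root. Hence
$$\Phi=p|W_1^<|/2-\#\{\text{roots in }W_1^<\}$$
satisfies $\mathbf Ee^\Phi\le1$. Do the same for the reverse order. Since there are no loops, the two sets cover $W_1$. All these functions are additive and depend only on variables near $Z$, so Section 2.3 applies.

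**(5.4) Lemma.** *If $\partial_\Gamma\Sigma\le3d^{0.1}|\Sigma|$, then $\Sigma$ is closed.*

*Proof.* Let the current batch be $i$. All but $O(d^{0.1}|\Sigma|/g)$ heads of $\Sigma$ have at least $g/2$ of their $G$-neighbors in $\Sigma$. So the set $U$ of any round has $O(d^{0.3}|\Sigma|/g)$ heads in $\Sigma$.

In each round, arcs of $Q_i$ are used only at heads in $U$, at most one at each. The whole batch therefore uses $o(|\Sigma|)$ arcs of $Q_i$ with heads in $\Sigma$. It follows that $O(d^{0.1}|\Sigma|)$ arcs of $Q_i$ enter $\Sigma^-$ from outside $\Sigma$.

By (5.1.1), $|\Sigma^+|-|\Sigma^-|=O(d^{0.1}|\Sigma|/g)$. The degrees of $Q_i$ are within 1 of $r_0$, so the number of its arcs leaving $\Sigma^+$ is also $O(d^{0.1}|\Sigma|)$. Apply Lemma 4.1(2). ∎

**(5.5) Lemma.** *We can choose sinks among the points of $A$ outside the planted items and the roots, never choosing a point in more than $K$ rounds, with the following property. If a closed set $\Sigma$ contains no sink head, then at least $2(C_1+1)g|\Sigma|/m$ arcs of $\Gamma$ join it to sink heads. The same holds for tails.*

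*Proof.* We treat heads; tails are treated separately in the same way. Put $\Lambda_0=200(C_0+C_1+1)$, $\Lambda=\Lambda_0/\pi$ and $K=200\Lambda_0$. A *candidate* is an eligible head that has been chosen in fewer than $K$ earlier rounds.

We choose sinks greedily, while building a measure $\psi$ on points which is zero at the start of the round. A point is *full* if it is adjacent to at least $\Lambda$ chosen sinks. It is *covered* if its $\psi$-mass is at least $\Lambda/m$. For a candidate $x$, consider the measure
$$\frac1g\sum_{z\in N_\Gamma(x),\ z\text{ not full}}u_z,$$
restricted to the uncovered points. If it has mass at least $1/2$, choose $x$ and add this measure to $\psi$. Continue until no unchosen candidate qualifies. Throughout, $\psi\le2\Lambda/m$ at every point.

Let $\Sigma$ be closed and contain no sink head. Call $x\in\Sigma$ *interior* if
$$\sum_{z\in N_G(x)}\big(\mathbf 1_{\Sigma^c}+M\mathbf 1_{\Sigma^c}\big)(z)\le\frac{d}{100a^2}.$$
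By (4.2.1), all but a negligible number of points of $\Sigma$ are interior. For an interior point, in every round,
$$P_\Gamma(x,\Sigma^c)+(P_\Gamma M)(x,\Sigma^c)\le1/50.$$

Whenever an interior head was chosen, it placed mass at least $1/4$ on $\Sigma$. The total mass placed on $\Sigma$ in all rounds is at most $2\Lambda d|\Sigma|/m$. Since $d/m=\pi^3$, at most $\pi|\Sigma|/25$ interior heads have been chosen $K$ times.

Counting arcs from $\Sigma^+$ shows that $\Sigma$ contains at least $\pi|\Sigma|/3$ heads of $A$. Using (∗) for planted vertices and roots, we conclude that $\Sigma$ contains at least $\pi|\Sigma|/4$ interior candidates.

Let $\Sigma_1$ and $\Sigma_2$ be the sets of full and covered points of $\Sigma$. No interior candidate $x$ qualifies, so
$$P_\Gamma(x,\Sigma_1)+(P_\Gamma M)(x,\Sigma_2)\ge0.4.$$
Summing over these candidates gives $|\Sigma_1|+|\Sigma_2|\ge\pi|\Sigma|/20$.

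Let $e$ be the number of arcs between $\Sigma$ and the sink heads. Clearly $\Lambda|\Sigma_1|\le e$. Each point $z$ contributes to the measures of at most $2\Lambda$ sinks, so
$$\frac\Lambda m|\Sigma_2|\le\psi(\Sigma)\le\frac eg+\frac{2\Lambda}g\|M\mathbf 1_\Sigma-\mathbf 1_\Sigma\|_1.$$
Together with (4.2.1), these inequalities give $e\ge\Lambda\pi g|\Sigma|/(100m)$, as required. ∎

**(5.6) Lemma.** *There is a set $F$ of planted and usable arcs with property (F).*

*Proof.* We verify the conditions of Lemma 2.5 for the contracted digraph of usable arcs. Let $I$ be a set of free heads, and let $J$ be the set of the other free heads. In *case 1*, $I$ contains no sink. In *case 2*, $I$ is arbitrary, and sink tails are counted together with served tails.

*Choosing $S$.* Let $X_0$ consist of the ordinary tails adjacent in $\Gamma$ to a root in $I$. In case 2, add all sink tails to $X_0$. Let $X_1$ consist of the ordinary tails outside $X_0$ with at least $g/2$ neighbors in $I$ in the graph $H$.

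Choose a maximal sequence of tails in $X_1$, each having at least $g/4$ neighbors in $I$ not adjacent to its predecessors, with adjacency taken in $H$. Denote the set of these tails by $Z_2$, and put $W=N_H(Z_2)\cap I$. Then $|Z_2|\le4|W|/g$. Every tail of $X_1$ has at least $g/4$ neighbors in $W$, so $|X_1|\le8|W|$. Sample $W$ with probability $8\log d/g$, and add one head for each tail missed. This gives a set $S_1\subset W$ of size $O(|W|\log d/g)$ that serves all of $X_1$.

Next, while some head of $I$ has usable arcs from more than 100 ordinary tails not yet counted, add it to a set $S_2$. Put $S=S_1\cup S_2$. Let $X$ be the set of ordinary tails now counted, and let $\bar X$ be the set of the other ordinary tails. Put
$$e^+=e_\Gamma(X,J),\qquad e^-=e_\Gamma(\bar X,I).$$
Every tail added by $S_2$ has at least $g/3$ arcs into $J$, so
$$g|S_2|\le0.03\,e^+. \tag{5.6.1}$$

*Bounding $e^-$.* Let $\Sigma=X\cup I$ in case 1, and $\Sigma=\bar X\cup J$ in case 2. In both cases $e_\Gamma(\Sigma,\Omega\setminus\Sigma)=e^++e^-$. Take the code of $\Sigma$ given by Lemma 2.4 and add $Z_2$ to it. Choose $\Theta$ so that $\Theta\cap\Omega=X\cup I$.

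By construction, $W_1\supset W$ contains no root, and $W_2$ misses $U$. Apply (5.3.2). Since $pg\ge a^{18}$ and $|Z_2|\le4|W_1|/g$, the contribution of $Z_2$ can be absorbed. We get
$$|W_1|=O\big(a^{-18}\log^2d\,(e^++e^-+|\Sigma|)\big),\qquad |W_2|=O\big(d^{-0.29}(e^++e^-+|\Sigma|)\big).$$
Each head of $I$ has at most 100 arcs of $H$ from $\bar X$, so $e^-\le100|W_1|+(r_0+1)|W_2|$. Consequently,
$$e^-+g|S_1|\le a^{-17}(e^++|\Sigma|). \tag{5.6.2}$$

*Counting arcs.* At least $\sum_{u\text{ root tail}}x_u(I)$ root tails are served. For a free head $y$, put
$$\phi(y)=\sum_{u\text{ root tail}}\big(g\,x_u(y)-\mathbf 1_{uy\in\Gamma}\big).$$
For $\Sigma'\subset\Omega$, define
$$\Psi(\Sigma')=\big[e_\Gamma(\Sigma',\Pi^-)-e_\Gamma(\Sigma',\Pi^+)\big]+\Big[\sum_{z\in\Sigma'^-}(\deg_\Gamma z-g)-\sum_{z\in\Sigma'^+}(\deg_\Gamma z-g)\Big]+\sum_{y\in\Sigma'^-}\phi(y).$$
Summing the degrees over $X$ and over $I$ gives
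$$g\Big(|X|+\sum_{u\text{ root tail}}x_u(I)-|I|\Big)=e^+-e^-+\Psi(X\cup I).$$
The same identity applied to all of $\Omega$ gives $\Psi(\Omega)=0$. Hence $\Psi(X\cup I)=\pm\Psi(\Sigma)$. By (5.6.1) and (5.6.2), it remains to prove that
$$0.9\,e^+\ge|\Psi(\Sigma)|+a^{-17}|\Sigma|. \tag{5.6.3}$$

To estimate the last term of $\Psi$, distribute each $\phi(y)$ equally among the ordinary tails adjacent to $y$. Each share is $o(1)$, because $y$ has at most $3a^{20}$ root neighbors and $x_u(y)=O(a^{-198})$. A tail $v$ receives $\sum_{u\text{ root tail}}c(u,v)+O(d^{-1/2})$ in total. By (5.3.1),
$$\Big|\sum_{y\in\Sigma^-}\phi(y)\Big|\le2a^{-10}|\Sigma|+o(e^++e^-).$$

The two brackets in $\Psi(\Sigma)$ are $O(s|\Sigma|)$. Thus (5.6.3) holds if $e^+\ge d^{0.1}|\Sigma|$.

Otherwise, (5.6.2) gives $\partial_\Gamma\Sigma\le3d^{0.1}|\Sigma|$, so $\Sigma$ is closed by Lemma 5.4. The first bracket is then at most $C_1g|\Sigma|/m$ in absolute value, by Lemma 5.2(4).

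The second bracket is negligible. Indeed, in (5.1.1), a planted or discarded arc with both ends in $\Sigma$ cancels, and those with one end in $\Sigma$ are bounded by Lemma 4.6(5). The contributions of $Y$ and of the ignored loops are negligible by (∗).

Finally, in case 1 the set $\Sigma$ contains no sink head, and in case 2 it contains no sink tail. In either case the arcs supplied by Lemma 5.5 run between $X$ and $J$. So $e^+\ge2(C_1+1)g|\Sigma|/m$. Since $g/m\ge a^{-4}$, inequality (5.6.3) follows. ∎

## 6. Patching the cycles. Proof of Proposition 3.2

After all rounds are finished, we modify the sets $F$. We replace planted arcs by arcs of $R$ that join planted vertices of the same round and were not spent at that round. By the definition of spent arcs, different rounds never compete for an arc.

**(6.1) The digraph of nodes.** Fix a round. For planted nodes $x,y$, write $x\Rightarrow y$ if an unspent arc of $R$ joins the tail of $x$ to the head of $y$. Put $D=\lambda\nu\ell r$, which is of order $a^{199}\ell$, with the value of $\lambda$ for rods in Lemma 5.2(1).

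The tests (T2) and Lemma 5.2(2) give the following.

- All in- and out-degrees of $\Rightarrow$ are $(1+O(T^{-125}))D$.
- Every node has at least $\pi D/2$ out-neighbors with tail in $A$, and at least $\pi D/2$ in-neighbors with head in $A$.
- A sparse arc $v\to u$ lies in $O(T^{-125}D^2)$ four-cycles on tails and heads of nodes.

For the last assertion, the number of node heads in $N_R(v^+)\cap N_R(y)$ is $D\operatorname{codeg}_R(v^+,y)/r+O(T^{-125}D)$. Sum this over the node tails $y\in N_R(u^-)$, using the last kind of test in (T2).

By (2.6.1), it follows that
$$\text{at most }T^{-40}D^2\text{ sparse arcs run between two sets of at most }\ell T\text{ nodes.} \tag{6.1.1}$$

**(6.2) Moves.** Call two nodes *close* if they are equal, or if they lie on the same component of $F$ with fewer than $\ell T^{-4}$ nodes between them. A *move* is a path $x_0\Rightarrow\dots\Rightarrow x_T$ with no two close nodes, such that the head of $x_0$ and the tail of $x_T$ lie in $A$. These two points are the *ends* of the move. Performing the move replaces its $T+1$ nodes by the $T$ arcs joining them, and leaves its ends uncovered.

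Select the moves of all rounds independently, each with probability $\sigma D^{-T}$, where $\sigma=a^3/(\ell T)$. The moves with a given node at a given position have total probability at most $2\sigma$.

We declare two kinds of conflicts:

- two moves of the same round that contain close nodes;
- 22 moves with a common end.

By Lemma 4.6(1), the moves with a given end have total probability $O(a^{260}\ell\sigma)$, which is at most $a^{-30}$. So the conflicts have weight at most $\gamma=T^{-2}$.

We define the modified set $F'$ for every outcome, including those with conflicts. A *link* is either a node lying on no selected move, or an arc $x_i\Rightarrow x_{i+1}$ of a selected move such that neither $x_i$ nor $x_{i+1}$ lies on another selected move. Links of the second kind are *new*. Obtain $F'$ from $F$ by deleting all nodes and adding all links. Then $F'$ covers each point at most once.

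Call a cycle of $F'$ *dense* if it contains a dense rod or a dense new link. Call any other cycle *long* if it has more than $\ell T$ links, and *short* otherwise.

**(6.3) Lemma.** *There is an outcome without conflicts in which the long and short cycles of all rounds have charges, supported on links, with total $O(1/a)$ at each point.*

*Proof.* Charge a long cycle uniformly on its links. By Lemma 4.6(1), such charges total $O(a^{260}/T)$ at each point.

On a short cycle we *mark* some nodes. If it has no new link, mark all its nodes. Otherwise, for each move contributing to the cycle, take the link $x_i\Rightarrow x_{i+1}$ on the cycle with the largest $i$. Follow the cycle from there to the next link of the same move, which starts at some $x_j$ with $j\le i$. Mark the nodes passed on the way.

Without conflicts, a short cycle has at least $\ell T^{-4}$ marked nodes. If it has no new link, it contains a sparse rod by (F). Otherwise, the $\ell T^{-4}$ nodes following $x_{i+1}$ along $F$ lie on no selected move, unless $F$ returns to $x_{i+1}$ sooner. In that event, the rod on this cycle of $F$ would be dense and would lie on our cycle, which is impossible.

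We claim that a given node $z$ is marked with probability at most $T^{-30}$.

Suppose first that $z$ is marked on a cycle with no new link. Then all selected moves miss a fixed sparse rod on the cycle of $F$ through $z$. Expose a walk of $\Rightarrow$ in both directions from a node of this rod, placed at a position $1\le i\le T-1$. Both ends lie in $A$ with probability at least $\pi^2/5$. The walk revisits the rod or has two close nodes with probability $O(T^{-2})$, since a neighborhood contains at most $q^{1/4}\ell$ vertices of the rod. Thus the moves meeting the rod have total probability $\Omega(\pi^2\sigma T\ell)\ge a$. None is selected with probability at most $e^{-a}$.

Suppose now that $z$ is marked by a move $\omega=(x_0,\dots,x_T)$. Consider the set $F'$ that results when $\omega$ is not selected. In it, $x_j$ follows $z$ within $\ell T$ links, and $x_{i+1}$ precedes both $z$ and $x_j$ within $\ell T$ links. Also, the arc $x_i\Rightarrow x_{i+1}$ is sparse. Conditioning on $\omega$ not being selected changes probabilities by a factor of at most 2. So it suffices to bound the total probability of such moves for each fixed $F'$.

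If $j<i$, there are at most $T^2$ choices of $i,j$ and at most $\ell T$ choices of $x_j$. Given $x_0,\dots,x_{i-1}$, the next two steps have the required form with relative weight at most $T^{-40}$, by (6.1.1). The total is $O(T^2\cdot\ell T\sigma\cdot T^{-40})$.

If $j=i$, the sparse arc joins two fixed sets of at most $\ell T$ nodes. By (6.1.1), the total is $O(T\sigma\cdot T^{-40}D)$. Both totals are $o(T^{-30})$, which proves the claim.

Put $n_0=\ell T^{-20}$. By Lemma 4.6(1), the expected number of rounds in which a given point is an end of a marked node is at most $n_0/T$. Introduce one bad event for each choice of a point, $n_0$ distinct rounds, and one possible short cycle in each of them. The event says that all these cycles occur, and that on each of them the node at this point is marked.

Such an event depends only on the moves with a node having an end on one of these cycles. With $\tau_\omega=d^{-2T}$, its exponent in (2.2.1) is $O(\gamma n_0a^3T)+o(1)=o(n_0)$.

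Fix a move, and sum over the events that depend on it. Choose one of the $2T+2$ points of its nodes and a cycle through that point. Different cycles through a point are mutually exclusive. There are then at most $2\ell T$ choices of the distinguished point. Since rounds are independent, the other $n_0-1$ rounds contribute at most $(n_0/T)^{n_0-1}/(n_0-1)!$. The left side of (2.2.1) is therefore at most $e^{-n_0}$, which is less than $d^{-2T}$.

We can thus avoid all conflicts and all these events. Charge each short cycle uniformly on its marked nodes. The total at a point is at most $n_0/(\ell T^{-4})=T^{-16}$. ∎

**(6.4) Dense cycles.** Fix this outcome and a round. On each dense cycle, choose an *active* arc: a dense arc of a dense rod, or a dense new link.

Let $e=(v\to u)$ be active. By (4.5.1) and Lemma 5.2(1), the sum of $\varphi_e$ over the planted anchors is $\Omega(\nu m)$. Omit the at most $2\log^2d$ anchors containing the other end of a spent arc at $v^+$ or $u^-$. The sum is still at least an integer $N_0=\Omega(\nu m)$ that does not depend on $e$.

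In each remaining anchor, spread the value of $\varphi_e$ equally over the partners of $e$ at even positions. Each receives at most $\ell^{-3}$. An arc $v'\to u'$ is a partner of at most $\ell^3$ active arcs, because their tails are vertices of planted rods or fillers in $N_R(u'^-)$. So each arc receives at most 1 in total.

By integrality of flows, we can give every active arc $N_0$ partners at even positions in distinct anchors, with no partner given twice.

Now repeat the following operation while possible. Take a cycle with an active arc $v\to u$ that has an assigned partner $v'\to u'$ in another component. Replace these two arcs by $v\to u'$ and $v'\to u$. This merges the two components. If the other component was a path, the result is a path. If it was a cycle, the result inherits its charge or its active arc.

No operation removes a charged link, an anchor arc at an odd position, or a partner assigned to a different active arc. At the end, a cycle that still has an active arc contains all the partners assigned to that arc. Since components only merge, it also contains all the arcs at odd positions of $N_0$ anchors. Charge it uniformly on these arcs.

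By Lemma 4.6(1), the total of these charges at a point, over all rounds, is
$$O\Big(\frac{\nu d\ell'}{N_0\ell'}\Big)=O\Big(\frac dm\Big).$$

**(6.5) Proof of Proposition 3.2.** Let $F_1,\dots,F_{d-d'}$ be the modified sets, one for each round. Part (1) follows from Lemma 6.3 and Section 6.4.

Discard at both ends of every selected move, and give the other end of each discarded arc a new arc. Each point of $A$ is a sink at most $K$ times and an end of at most 21 selected moves. So part (2) holds.

Let $G'$ consist of all arcs outside $L$ and the $F_i$. Whenever some $F_i$ misses a point, we have discarded at that point. Each discarded arc has been replaced at its other end. Hence $G'$ is $d'$-regular.

At every point, $G'$ contains all but at most $s$ arcs of $R$. It contains at most $2d/a^2$ other arcs there, coming from the final $\Gamma$, the unused graphs $Q_i$, and the new arcs. Thus $d'=(1+o(1))d/a$. By Lemma 4.1(3), $G'$ is $(d/2)$-diffuse. By the same lemma and the choice of $A$, the set $A\cup B$ occupies at most a fraction $\beta+2\pi+4/a$ of each of its neighborhoods. This proves part (3). ∎
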